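\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cP}{\mathcal P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ee}{\mathrm e}
\newcommand{\da}{d\mathrm a}
\newcommand{\bu}{\boldsymbol u}
\newcommand{\bc}{\boldsymbol c}

\newtheorem{Theorem}{Theorem}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Large Genus Asymptotics for Volumes of Divisors\\ on the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the large genus asymptotics of the volume of a divisor class on $\Mbar_{g,n}$, whether or not the class is nef. The formula holds for fixed $n$, uniformly over the classes $12\lambda+\sum c_i\psi_i-b\delta_0-\sum b_e\delta_e$ with bounded nonnegative coefficients. It is the top power of $\kappa_1$, times one explicit factor for each marked point, times a function of $b$. For $b\ge1$ this function is the limiting probability that a random hyperbolic surface has no closed geodesic shorter than $2\pi\sqrt{b-1}$. In particular, we obtain the asymptotics, with the exact constant, of the canonical volume of the moduli space of curves.
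\end{abstract}

\section{Introduction}\label{s:intro}

Let $\Mbar_{g,n}$ be the moduli stack of stable complex curves of genus $g$ with $n\ge0$ marked points, and let $N=3g-3+n$ be its dimension. For $g\ge3$ its real Picard group has a basis formed by the Hodge class $\lambda$, the cotangent classes $\psi_1,\dots,\psi_n$, the class $\delta_0$ of the divisor of irreducible nodal curves, and the classes $\delta_e$ of the other boundary divisors, which we call \emph{reducible}. Put $\delta=\delta_0+\sum_e\delta_e$. The class
\[
\kappa=\kappa_1=12\lambda+\psi_1+\dots+\psi_n-\delta
\]
is ample, and $2\pi^2\kappa$ is the class of the Weil--Petersson form.

The \emph{volume} of a rational divisor class $D$ is
\[
\vol(D)=\lim_{m\to\infty}\frac{N!}{m^N}\dim H^0\big(\Mbar_{g,n},mD\big),
\]
where $m$ is sufficiently divisible. It extends continuously to real classes~\cite{Laz}. When $D$ is nef, the volume is the intersection number $D^N$, and it can be expressed through intersection numbers of $\psi$-classes. The nef cone is narrow, however: on $\Mbar_g$ the class $12\lambda-b\delta$ is nef only for $0\le b\le\frac{12}{11}$, see~\cite{CH}. The canonical class lies well outside it. There the volume depends on base loci that are not known.

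We show that in large genus the volume is nevertheless given by a closed formula. Introduce the entire functions
\begin{gather*}
S(u)=\frac{\sinh\pi\sqrt u}{\pi\sqrt u}=\prod_{k\ge1}\Big(1+\frac u{k^2}\Big),\qquad
\Lambda(t)=\pi^2\int_0^tS(u)^2\,du=\int_0^{2\pi\sqrt t}\frac{\cosh x-1}{x}\,dx .
\end{gather*}
For $R\ge1$ denote by $\cP_R(g,n)$ the set of real classes
\begin{gather}\label{eq:D}
D=12\lambda+\sum_{i=1}^nc_i\psi_i-b\,\delta_0-\sum_eb_e\delta_e,\qquad c_i,\,b,\,b_e\in[0,R].
\end{gather}
The coefficient $12$ is only a normalization, as the volume is homogeneous. For such a class put
\[
\Pi(b,\bc)=\ee^{-\Lambda(b-1)}\prod_{i=1}^nS(c_i-1),
\]
and define $\varepsilon(D)$ by
\[
\vol(D)=\kappa^N\cdot\big(\Pi(b,\bc)+\varepsilon(D)\big).
\]

\begin{Theorem}\label{th:main}
For every $n\ge0$ and every $R\ge1$,
\[
\lim_{g\to\infty}\ \sup_{D\in\cP_R(g,n)}|\varepsilon(D)|=0 .
\]
\end{Theorem}

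The \emph{canonical volume} of a variety is the volume of the canonical class of any smooth projective model. It is the birational invariant that governs the growth of plurigenera. Below, $C_{\rm MZ}$ is the Mirzakhani--Zograf constant from~\eqref{eq:MZ}.

\begin{Corollary}\label{cor:K}
As $g\to\infty$, the canonical volume of the moduli space of curves of genus $g$ is asymptotic to
\[
C_{\rm MZ}\cdot\ee^{-\Lambda(11/13)}\cdot\Big(\frac{13}{12}\Big)^{3g-3}\cdot\frac{2^{g-3}\,(3g-3)!\,(2g-3)!}{\pi^{2g}\sqrt g},
\qquad \Lambda\big(\tfrac{11}{13}\big)=33.89\ldots
\]
\end{Corollary}

\begin{Corollary}\label{cor:almostnef}
Fix $n$ and $R$. As $g\to\infty$, one has $\vol(D)\sim D^N$ uniformly over the classes $D\in\cP_R(g,n)$ with all $c_i\ge1/R$. For the Hodge class on $\Mbar_g$ one has
\[
(12\lambda)^{3g-3}\sim\ee^{-\Lambda(-1)}\,\kappa^{3g-3},\qquad \ee^{-\Lambda(-1)}=11.44\ldots
\]
\end{Corollary}

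\begin{proof}[Proof of Corollaries~\ref{cor:K} and~\ref{cor:almostnef}]
Let $g\ge4$, and let $\delta_1$ be the class of the divisor of elliptic tails. By~\cite{HM}, pluricanonical forms on a smooth model of the coarse space are the sections of multiples of
\[
13\lambda-2\delta-\delta_1=\tfrac{13}{12}\big(12\lambda-\tfrac{24}{13}\delta-\tfrac{12}{13}\delta_1\big).
\]
Apply Theorem~\ref{th:main} with $b=\frac{24}{13}$ and substitute~\eqref{eq:MZ}. The first assertion of Corollary~\ref{cor:almostnef} follows by comparing Theorem~\ref{th:main} with Proposition~\ref{pr:top} below, since $S>0$ on $(-1,\infty)$. The second is the case $n=0$, $b=b_e=0$.
\end{proof}

\begin{Remark}
For $n=0$ and $t>0$, the theorem says that the proportion of sections of $m\kappa$ vanishing along the boundary to order at least $mt$ tends to $\ee^{-\Lambda(t)}$, when first $m\to\infty$ and then $g\to\infty$. By a theorem of M.~Mirzakhani and B.~Petri~\cite{MP}, this is also the limiting probability that a random hyperbolic surface has systole at least $2\pi\sqrt t$. Thus the order of vanishing and the systole have the same limit law, after the substitution $\ell=2\pi\sqrt t$.
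\end{Remark}

\begin{Remark}
We keep $n$ and $R$ fixed and prove no rate of convergence. The behavior of the volume when $b$ grows with $g$ is left open.
\end{Remark}

\textbf{Motivation.}
V.~Delecroix, \'E.~Goujard, P.~Zograf and A.~Zorich~\cite{DGZZ} compared the intersection numbers $\int\psi_1^{d_1}\cdots\psi_n^{d_n}$ with the product
\[
\frac{(6g-5+2n)!!}{g!\,24^g}\prod_{i=1}^n\frac1{(2d_i+1)!!}.
\]
They derived a lower bound from the Virasoro recursion by discarding the terms that come from reducible curves. Their conjecture that the product is asymptotically exact is one instance of a general expectation: in large genus the geometry of moduli space should simplify and become universal.

One would like to know whether this applies only to intersection numbers, or also to the linear systems on $\Mbar_{g,n}$, which carry its birational geometry. Theorem~\ref{th:main} shows that it applies to their volumes. The same double factorials appear, through
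\[
S(u)=\sum_{d\ge0}\frac{u^d}{d!}\cdot\frac{(\pi^2/2)^d}{(2d+1)!!},
\]
and Lemma~\ref{lm:det} identifies this series with a determinant attached to the hyperbolic plane.

\subsection{State of the art}

The conjecture of~\cite{DGZZ} was proved by A.~Aggarwal~\cite{Agg} for $n=o(\sqrt g)$. Further uniform results are due to J.~Guo, D.~Yang and D.~Zagier~\cite{GYZ}. For mixed $\psi$ and $\kappa$ numbers put
\[
v_{g,n}(\bu)=\int_{\Mbar_{g,n}}\exp\Big(\kappa+\sum u_i\psi_i\Big),\qquad v_{g,n}=v_{g,n}(\boldsymbol0)=\frac{\kappa^N}{N!},\qquad V_{g,n}=(2\pi^2)^Nv_{g,n}.
\]
By~\cite{M07}, $(2\pi^2)^Nv_{g,n}(\bu)$ is the Weil--Petersson volume of the space of hyperbolic surfaces with boundary lengths $2\pi\sqrt{u_i}$.

\begin{NNTheorem}[{\cite[Lemma 3.2]{M13}, \cite{MZ}, \cite[Proposition 3.1]{MP}}]
For all stable $(g,n)$ and all $u_i\ge0$,
\begin{gather}\label{eq:Mbounds}
v_{g,n}(\bu)\le v_{g,n}\exp\Big(\pi\sum\sqrt{u_i}\Big),\qquad\text{and}\qquad V_{g,n}\le V_{g+1,n-2}\quad\text{if }n\ge4 .
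\end{gather}
There is a constant $C_{\rm MZ}>0$ such that for fixed $n$, fixed $u_i\ge0$ and $g\to\infty$,
\begin{gather}\label{eq:MZ}
V_{g,n}\sim C_{\rm MZ}\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g},\qquad \frac{v_{g,n}(\bu)}{v_{g,n}}\to\prod_{i=1}^nS(u_i).
\end{gather}
\end{NNTheorem}

Zograf conjectured that $C_{\rm MZ}=1/\sqrt\pi$. See~\cite{LX,WLQ} for recent work on this constant and on uniform estimates. We also use two facts about random surfaces.

\begin{NNTheorem}[\cite{MP,MT}]
Let $X\in\cM_g$ be random with respect to the Weil--Petersson measure. Fix $\ell,w>0$ and let $g\to\infty$.
\begin{enumerate}
\item[\rm(a)] The number of primitive closed geodesics on $X$ of length at most $\ell$ converges in law to a Poisson variable with mean $\Lambda(\ell^2/4\pi^2)$.
\item[\rm(b)] With probability tending to $1$, every simple closed geodesic of length at most $\ell$ has an embedded collar of half-width $w$.
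\end{enumerate}
\end{NNTheorem}

For classes that are not nef, research has concentrated on deciding whether the volume is positive. The canonical volume is positive for $g\ge24$ by~\cite{HM,EH}. The closest earlier work is the recent theorem of B.~Bakker and S.~Grushevsky~\cite{BG}: the least slope of an effective divisor on $\Mbar_g$ has order $(\log g)^{-2}$. This answered a long-standing question, see~\cite{CFM}. Their theorem locates the boundary of the big cone, and Theorem~\ref{th:main} computes the volume inside it. Our proof does not use~\cite{BG}. It shows again that the slope tends to zero, but does not give the rate.

We know of no earlier asymptotic formula for the volume of a class that is not nef. The nef case follows from~\eqref{eq:Mbounds}, \eqref{eq:MZ} and an estimate for a sum over graphs (Section~\ref{s:nef}). It includes the number $\lambda^{3g-3}$, which gives the degree of the Jacobian locus and was bounded from above in~\cite{Gru}.

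The main step is a sharp upper bound (Section~\ref{s:upper}). A section vanishing to high order at the boundary is exponentially small at every surface that contains a long annulus, so such surfaces do not contribute to the volume. The upper bound on $\Mbar_{g-1,n+2}$ then implies the matching lower bound on $\Mbar_{g,n}$ (Section~\ref{s:lower}).

Several tools are borrowed. Counting sections by their order of vanishing at the boundary goes back to Y.-S.~Tai~\cite{Tai}. The maximum principle for the norm of a cusp form is classical. Both belong to the study of slopes, for which the reader should compare~\cite{BG}. The local estimate for Bergman functions is R.~Berman's~\cite{Ber}, and the curvature formulas are S.~Wolpert's~\cite{W85,W86,W90}.

\section{Nef classes and reducible curves}\label{s:nef}

The standard facts on $\Mbar_{g,n}$ used here can be found in~\cite{ACG}. The classes $\lambda$ and $\psi_i$ are nef. For a stable graph $\Gamma$ let $\xi_\Gamma\colon\Mbar_\Gamma=\prod_\alpha\Mbar_{g_\alpha,n_\alpha}\to\Mbar_{g,n}$ be the gluing map, where $\alpha$ runs over the vertices. Let $E(\Gamma)$ be the set of edges. The classes $\kappa$ and $\lambda$ pull back to the sums of the same classes on the factors.

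We begin with some consequences of~\eqref{eq:Mbounds} and~\eqref{eq:MZ}. The polynomials $v_{g,n}(\bu)$ have nonnegative coefficients, so
\begin{gather}\label{eq:complex}
|v_{g,n}(\bu)|\le v_{g,n}\exp\Big(\pi\sum\sqrt{|u_i|}\Big)\qquad\text{for }\bu\in\mathbb C^n .
\end{gather}
By Vitali's theorem, the second limit in~\eqref{eq:MZ} is therefore locally uniform on $\mathbb C^n$. For fixed $n$ and $k$,
\begin{gather}\label{eq:ratios}
v_{g-k,n+2k}\sim(2\pi^2)^kv_{g,n},\qquad v_{g,n}\sim(4g)^nv_{g,0}.
\end{gather}
Put $\chi=2g-2+n$ and $W(\chi)=(4\pi^2\chi/\ee)^\chi/\chi$. For fixed $n$, the ratio $V_{g,n}/W(\chi)$ lies between two positive constants. The second inequality in~\eqref{eq:Mbounds} reduces any $n$ to $n\le3$ without changing $\chi$. Hence there is an absolute constant $C_1$ such that
\begin{gather}\label{eq:W}
V_{g,n}\le C_1W(2g-2+n)\qquad\text{for all stable }(g,n).
\end{gather}

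Estimates of the following kind occur in~\cite{M13,MP,Agg}. We need one with no bound on the number of edges.

\begin{Lemma}\label{lm:graphs}
Fix $n\ge0$ and $a\ge1$. The sum over stable graphs of type $(g,n)$ with at least two vertices satisfies
\[
\sum_\Gamma\frac{a^{|E(\Gamma)|}}{|\Aut\Gamma|}\prod_\alpha v_{g_\alpha,n_\alpha}=O\big(g^{-1/2}\big)\,v_{g,n}.
\]
\end{Lemma}

\begin{proof}
Since $\dim\Mbar_\Gamma=N-|E(\Gamma)|$, we may replace $v$ by $V$ on both sides at the cost of changing $a$. Consider the graphs with $k$ vertices, and label the vertices. The legs can be placed in $k^n$ ways. Let $\chi_\alpha=2g_\alpha-2+n_\alpha\ge1$, so that $\sum\chi_\alpha=\chi$. Let $m_\alpha\le\chi_\alpha+2$ be the number of ends of edges at $\alpha$, and let $M=\sum m_\alpha$. These data determine the genera $g_\alpha$. The ends can be paired in $(M-1)!!\le\sqrt{M!}$ ways. Counting orbits and using~\eqref{eq:W}, we bound the contribution of these graphs by
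\begin{gather}\label{eq:kvertices}
\frac{k^nC_1^k}{k!}\sum_{(\chi_\alpha)}\prod_\alpha W(\chi_\alpha)\sum_{(m_\alpha)}\frac{a^{M/2}\sqrt{M!}}{\prod_\alpha m_\alpha!}.
\end{gather}

Put $x_\alpha=\chi_\alpha/\chi$ and $y_\alpha=\frac12(x_\alpha+1/k)$. As $\sum y_\alpha=1$, the multinomial theorem gives $M!\le\prod m_\alpha!\,y_\alpha^{-m_\alpha}$. Since $\max(x_\alpha,1/k)\le 2y_\alpha$ and $m_\alpha\le\chi_\alpha+2$, we have
\[
y_\alpha^{-m_\alpha/2}\le2^{m_\alpha/2}\,k\,x_\alpha^{-\chi_\alpha/2}.
\]
So the inner sum in~\eqref{eq:kvertices} is at most $\prod_\alpha\big(C_2\,k\,x_\alpha^{-\chi_\alpha/2}\big)$, where $C_2=\sum_{m\ge0}(2a)^{m/2}/\sqrt{m!}$. Also $\prod W(\chi_\alpha)=W(\chi)\,\chi\prod\big(x_\alpha^{\chi_\alpha}/\chi_\alpha\big)$ and $k^k\le\ee^kk!$. Thus~\eqref{eq:kvertices} is at most
\[
W(\chi)\,k^n(\ee C_1C_2)^k\sum_{(\chi_\alpha)}\chi\prod_\alpha\frac{x_\alpha^{\chi_\alpha/2}}{\chi_\alpha}.
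\]
The largest $\chi_\alpha$ can occupy $k$ positions, and it is at least $\chi/k$. The others are at most $\chi/2$. Hence the last sum is at most $k^2s^{k-1}$, where
\[
s=\sum_{1\le j\le\chi/2}(j/\chi)^{j/2}\le\chi^{-1/2}\sum_{j\ge1}\sqrt j\,2^{-(j-1)/2}=O\big(\chi^{-1/2}\big).
\]
Summing over $k\ge2$ proves the lemma.
\end{proof}

\begin{Proposition}\label{pr:top}
Fix $n$ and $R$. As $g\to\infty$, one has $D^N/\kappa^N-\Pi(b,\bc)\to0$ uniformly over $D\in\cP_R(g,n)$.
\end{Proposition}

\begin{proof}
Write $D=\kappa+\sum u_i\psi_i-t\delta_0-\sum t_e\delta_e$ with $u_i=c_i-1$, $t=b-1$ and $t_e=b_e-1$. For an edge $f$ of a stable graph, let $t_f$ be $t$ or $t_e$ according to the type of the corresponding node. The boundary has normal crossings, and the normal bundle of the branch given by $f$ has class $-\psi_f'-\psi_f''$. Therefore
\[
\exp\Big(-t\delta_0-\sum t_e\delta_e\Big)=\sum_\Gamma\frac1{|\Aut\Gamma|}\,\xi_{\Gamma*}\prod_{f\in E(\Gamma)}\Big(-\int_0^{t_f}\ee^{s_f(\psi_f'+\psi_f'')}\,ds_f\Big).
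\]
It follows that $D^N/N!$ is a sum over $\Gamma$ of integrals of products of the polynomials $v_{g_\alpha,n_\alpha}$. These are evaluated at $u_i$ on the legs and at $s_f$ on both ends of each edge $f$. By~\eqref{eq:complex} and Lemma~\ref{lm:graphs}, the graphs with at least two vertices contribute $O(g^{-1/2})v_{g,n}$.

The graph with one vertex and $k$ loops contributes
\[
\frac{(-1)^k}{2^kk!}\int_0^t\!\cdots\!\int_0^tv_{g-k,n+2k}(\bu,s_1,s_1,\dots,s_k,s_k)\,ds_1\cdots ds_k .
\]
Divide by $v_{g,n}$. By~\eqref{eq:complex} and~\eqref{eq:W}, the quotient has absolute value at most $C^{k+1}/k!$, with $C$ depending only on $n$ and $R$. For fixed $k$ it converges uniformly to $\frac1{k!}(-\Lambda(t))^k\prod S(u_i)$, by~\eqref{eq:MZ} and~\eqref{eq:ratios}. Now sum over $k$.
\end{proof}

We turn to volumes. On any of our stacks, $\vol(D)$ means $\vol(f^*D)/\deg f$, where $f$ is a generically finite surjection from a smooth projective variety. This is independent of $f$, and it agrees with the definition in the introduction for $g\ge3$. The volume does not decrease when an effective or a nef class is added. On a stack of dimension $d$ we write
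\[
\nu(D)=\vol(D)/d!,
\]
so that $\nu(\kappa)=v_{g,n}$.

\begin{Lemma}\label{lm:restrict}
Let $\Gamma$ be a stable graph with one edge, and let $\delta_\Gamma$ be the class of the corresponding boundary divisor. For every real class $D$ and every $T\ge0$,
\[
0\le\nu(D)-\nu(D-T\delta_\Gamma)\le\frac1{|\Aut\Gamma|}\int_0^T\nu\big(\xi_\Gamma^*(D-s\delta_\Gamma)\big)\,ds .
\]
\end{Lemma}

\begin{proof}
Choose $f$ as above and write $f^*\delta_\Gamma=\sum k_jE_j$ with prime divisors $E_j$. The volume is of class $C^1$ on the big cone. Its derivative at $L$ in the direction $E_j$ is $N$ times the restricted volume~\cite[Theorem A and Corollary C]{BFJ}, so it is at most $N\vol(L|_{E_j})$.

Take $L=f^*(D-s\delta_\Gamma)$. The components contracted by $f$ have $\vol(L|_{E_j})=0$. The map $\xi_\Gamma$ has degree $|\Aut\Gamma|$ onto its image, so the projection formula gives
\[
\sum_jk_j\vol(L|_{E_j})=\frac{\deg f}{|\Aut\Gamma|}\vol\big(\xi_\Gamma^*(D-s\delta_\Gamma)\big).
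\]
Integrate over the interval of $s$ on which $L$ is big. Beyond this interval the volume is zero.
\end{proof}

For a one-edge graph $\Gamma$, the pull-back $\xi_\Gamma^*D$ of a class~\eqref{eq:D} is described by the following rule. On each factor it again has the form~\eqref{eq:D}. The old marked points keep their coefficients $c_i$. The two new points receive the coefficient of $-\delta_\Gamma$ in $D$. Each boundary divisor of $\Mbar_\Gamma$ receives the coefficient that $D$ assigns to the type of its node in the glued curve. In particular, all coefficients stay in $[0,R]$.

\begin{Corollary}\label{cor:reducible}
Fix $n$ and $R$. For $D\in\cP_R(g,n)$ one has $\nu(D)=O(v_{g,n})$. If $D,D'\in\cP_R(g,n)$ differ only in the coefficients $b_e$, then $\nu(D)-\nu(D')=O(g^{-1/2})v_{g,n}$.
\end{Corollary}

\begin{proof}
The class $P=12\lambda+R\sum\psi_i$ is nef, and $P-D$ is a sum of nef and effective classes. By Proposition~\ref{pr:top} there is a constant $C$ such that $\nu(P)\le Cv_{h,m}$ on $\Mbar_{h,m}$, for all stable $(h,m)$ with $m\le n+1$. This proves the first claim.

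Let $\Gamma$ have one edge and two vertices. By the pull-back rule, $\nu(\xi_\Gamma^*D)\le C^2v_{g_1,n_1}v_{g_2,n_2}$ for every $D\in\cP_R(g,n)$. Pass from $D$ to $D'$ by changing one coefficient at a time, and apply Lemmas~\ref{lm:restrict} and~\ref{lm:graphs}.
\end{proof}

We may therefore choose the coefficients $b_e$ as we like. Let $p\colon\Mbar_{g,n}\to\Mbar_g$ be the forgetful map. Let $\omega_i$ be the pull-back of $\psi$ under the map $\Mbar_{g,n}\to\Mbar_{g,1}$ that keeps only the $i$-th point. The class $\omega_i$ is nef. It equals $\psi_i$ minus the sum of the divisors of rational tails carrying the $i$-th point. For $b,c_i\in[0,R]$ put
\[
D_{b,\bc}=p^*(12\lambda-b\delta)+\sum_{i=1}^nc_i\omega_i\ \in\ \cP_{(n+1)R}(g,n).
\]
Its coefficients at $-\delta_0$ and $\psi_i$ are $b$ and $c_i$. Its volume is nonincreasing in $b$ and nondecreasing in each $c_i$.

\begin{Corollary}\label{cor:nef}
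For fixed $n$, $\bc$ and $0\le b\le1$, one has $\nu(D_{b,\bc})/v_{g,n}\to\Pi(b,\bc)$ as $g\to\infty$.
\end{Corollary}

\begin{proof}
On $\Mbar_g$ we have $12\lambda-b\delta=b\kappa+12(1-b)\lambda$. So $D_{b,\bc}$ is nef, and Proposition~\ref{pr:top} applies.
\end{proof}

\section{Upper bound}\label{s:upper}

In this section $g\ge3$. We identify a real $(1,1)$-form $\frac i{2\pi}\sum a_{jk}\,ds_j\wedge d\bar s_k$ with the Hermitian form $(a_{jk})$. A metric on a line bundle has \emph{weight} $\phi$ if a local generator has squared norm $\ee^{-\phi}$. Its Chern form is then $\frac i{2\pi}\partial\bar\partial\phi$. Let $\da$ denote hyperbolic area. Tangent vectors to $\cM_g$ at $X$ are represented by harmonic Beltrami differentials $\mu$, with $\|\mu\|^2=\int_X|\mu|^2\da$.

We use the following results of Wolpert~\cite{W85,W86,W90}.
\begin{enumerate}
\item[(W1)] The form $\varkappa=\omega_{\rm WP}/2\pi^2$ corresponds to the Hermitian form $\frac1\pi\|\mu\|^2$. It is the Chern form of a metric on $\kappa$ that is smooth on $\cM_g$ and continuous on $\Mbar_g$.
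\item[(W2)] The hyperbolic metrics of the fibers of $\cM_{g,1}\to\cM_g$ define a metric on $\psi$ with positive Chern form $\Omega$. On the fibers, $\Omega=\da/2\pi$. On the $\Omega$-orthogonal lift of $\mu$ at a point $x\in X$, its value is $\big(2(2-\Delta)^{-1}|\mu|^2\big)(x)$, where $\Delta\le0$ is the Laplacian of $X$.
\end{enumerate}

The weights of the metric in (W2) are locally bounded above on all of $\Mbar_{g,1}$. Indeed, $\psi$ is the relative dualizing sheaf. It is generated by $dz$ near a smooth point of a fiber, and by $d\log z_1$ near a node $z_1z_2=q$. In the coordinate $z$, respectively $\log z_1$, a disc of fixed radius around each nearby point embeds in its fiber. The Schwarz lemma then bounds the hyperbolic density from above.

Fix rational numbers $t>0$ and $c_i>0$, and put
\[
Y=\Mbar_{g,n},\qquad U=p^{-1}(\cM_g),\qquad A=D_{1,\bc}=p^*\kappa+\sum c_i\omega_i .
\]
The nef class $A$ carries the product of the above metrics. This metric is smooth on $U$, its weights are locally bounded above on $Y$, and its Chern form is
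\[
\theta=p^*\varkappa+\sum c_i\Omega_i\ge0 ,
\]
where $\Omega_i$ is the pull-back of $\Omega$. For sufficiently divisible $m$, let $H_m\subset H^0(Y,mA)$ be the space of sections vanishing along $mt\,p^*\delta$. Then $\nu(D_{1+t,\bc})=\lim m^{-N}\dim H_m$.

We need three lemmas. The first says that a region where all these sections are small does not contribute to the volume. The second finds such a region. The third measures it.

\begin{Lemma}\label{lm:bergman}
Let $G\subset Q\subset U$, with $G$ measurable and $Q$ compact. Suppose there is $\eta>0$ such that
\[
\sup_G\|\sigma\|^2\le\ee^{-\eta m}\sup_Q\|\sigma\|^2\qquad\text{for all $m$ and all }\sigma\in H_m .
\]
Then $\nu(D_{1+t,\bc})\le\nu(A)-\int_G\theta^N/N!$.
\end{Lemma}

\begin{proof}
We first replace the metric by one that is smooth on $Y$. Every ample rational class has a smooth metric with semipositive Chern form, induced by a projective embedding of the coarse space. Let $\theta_0\ge0$ be such a form for the class $\kappa$ of $Y$, and let $\beta>0$ be rational. Since $A+\beta\kappa$ is ample, $A$ has a smooth weight $\phi_1$ on $Y$ with Chern form at least $-\beta\theta_0$. Likewise $p^*\delta$ has a smooth metric with Chern form at most $C\theta_0$, for some $C$. Let $|\tau|$ be the norm of its canonical section.

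Let $\phi$ be the weight of our metric on $A$, and put $\phi_2=\phi+\beta'\log|\tau|^2$. For small $\beta'>0$, the Chern form of $\phi_2$ is at least $\theta-\beta\theta_0$ on $U$, and $|\phi_2-\phi|\le\eta/4$ on $Q$. Moreover $\phi_2-\phi_1\to-\infty$ along $Y\setminus U$. For large $C'$, a regularized maximum $\phi_3$ of $\phi_2$ and $\phi_1-C'$ is therefore a smooth weight on $Y$ that equals $\phi_2$ near $Q$. Let $\theta_3$ be its Chern form. The form $\Theta=\theta_3+\beta\theta_0$ satisfies
\[
\Theta\ge0\ \text{ and }\ \Theta\ge\theta_3\ \text{ on }Y,\qquad \Theta\ge\theta\ \text{ on }Q,\qquad \int_Y\Theta^N=(A+\beta\kappa)^N .
\]

Choose any smooth strictly positive $(1,1)$-form $\Theta'\ge\Theta$. Give $H_m$ the $L^2$ norm defined by $m\phi_3$ and the measure $\Theta'^N/N!$. Let $B_m(y)$ be the maximum of the squared $m\phi_3$-norm of $\sigma(y)$ over the unit sphere of $H_m$. This is also the sum of the squared norms at $y$ over an orthonormal basis. Hence $\dim H_m=\int_YB_m\,\Theta'^N/N!$.

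Let $y$ be a point without automorphisms. Choose coordinates centered at $y$ in which $\Theta'(y)$ is the identity matrix. Since $\theta_3\le\Theta'$, we can choose a local generator for which $\phi_3(0)=0$ and $\phi_3(z)\le|z|^2+O(|z|^3)$. The submean inequality on the ball $|z|\le r/\sqrt m$ gives
\[
\limsup_{m\to\infty}m^{-N}B_m(y)\le\Big(\pi^{-N}\int_{|z|\le r}\ee^{-|z|^2}\,d\mathrm{Leb}\Big)^{-1}.
\]
The right-hand side tends to $1$ as $r\to\infty$. The same argument with $r=1$, in finitely many orbifold charts, gives $\sup_YB_m=O(m^N)$. By hypothesis, $B_m\le\ee^{-\eta m/2}\sup_YB_m$ on $G$. Fatou's lemma now yields
\[
\nu(D_{1+t,\bc})\le\int_{Y\setminus G}\Theta'^N/N! .
\]
Letting $\Theta'\to\Theta$, we get the bound $\big((A+\beta\kappa)^N-\int_G\theta^N\big)/N!$. Finally let $\beta\to0$.
\end{proof}

Consider the function
\[
F(h)=\frac{2\pi^2}h+2th,\qquad h>0 .
\]
It has a strict minimum at $h_*=\pi/\sqrt t$. Let $h_0>h_*$ and $r>0$. Call a smooth pointed curve $(X,x_1,\dots,x_n)$ \emph{$(h_0,r)$-admissible} if the following two conditions hold.
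\begin{itemize}
\item A neighborhood of the annulus $Z=\{\ee^{-h_0}\le|z|\le1\}$ embeds conformally in $X$, with noncontractible image.
\item The hyperbolic balls of radius $r$ centered at the points $x_i$ are embedded, pairwise disjoint, and disjoint from $Z$.
\end{itemize}

\begin{Lemma}\label{lm:schwarz}
Given $h_0>h_*$ and a compact set $Q_0\subset\cM_g$, there is a compact set $Q$ with $p^{-1}(Q_0)\subset Q\subset U$ and the following property. If $y\in p^{-1}(Q_0)$ is $(h_0,r)$-admissible and $\sigma\in H_m$, then
\[
\|\sigma(y)\|^2\le\ee^{-\eta m}\sup_Q\|\sigma\|^2,\qquad\text{where}\quad \eta=F(h_0)-F(h_*)-2\sum c_i\log\coth\frac r2 .
\]
\end{Lemma}

\begin{proof}
Let $y=(X,x_1,\dots,x_n)$ and $q_0=\ee^{-h_0}$. On $Z$ put $z_1=z$ and $z_2=q_0/z$. For $|q|<1$, replace $Z$ by
\[
Z_q=\{z_1z_2=q,\ |z_1|\le1,\ |z_2|\le1\},
\]
glued along the circles $|z_1|=1$ and $|z_2|=1$. This gives a holomorphic family of stable pointed curves $X_q$ over the unit disc, with $X_{q_0}=X$. The divisor $p^*\delta$ pulls back to the point $q=0$ with multiplicity one. Write $s=\log q$ and $h=-\log|q|$.

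We estimate $\varkappa$ along this family. On $Z_q$ use the coordinate $\zeta=\log z_1$, with real part $x\in[-h,0]$. Let $f$ be a real function with $f(0)=0$ and $f(-h)=1$. The map $\zeta\mapsto\zeta+\epsilon f(x)$ takes $Z_q$ to $Z_{q\ee^\epsilon}$ and extends by the identity to the rest of $X_q$. Hence $\partial/\partial s$ is represented by the Beltrami differential $\frac12f'(x)\,d\bar\zeta/d\zeta$, supported in $Z_q$. We take $f'(x)=-\frac2h\sin^2\frac{\pi x}h$.

By the Schwarz lemma, the hyperbolic metric of $X_q$ is at most the complete hyperbolic metric $\frac\pi h\,|d\zeta|/|\sin\frac{\pi x}h|$ of the open annulus. The harmonic representative $\mu$ of a tangent vector has the least $L^2$ norm. Therefore
\[
\|\mu\|^2\le2\pi\int_0^h\frac{\sin^4(\pi x/h)}{h^2}\cdot\frac{\pi^2}{h^2\sin^2(\pi x/h)}\,dx=\frac{\pi^3}{h^3}.
\]
By (W1), the value of $\varkappa$ on $\partial/\partial s$ is at most $\pi^2/h^3=\partial_s\partial_{\bar s}F(h)$.

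Choose a coordinate $w_i$ on the ball around $x_i$ in which the metric of $X$ is $2|dw_i|/(1-|w_i|^2)$. The ball is $\{|w_i|<\tanh\frac r2\}$, and it is contained in every $X_q$. Thus $dw_i$ trivializes $\omega_i$ along the family, and we can write
\[
\sigma=\sigma_0\otimes\bigotimes_i(dw_i)^{mc_i},
\]
where $\sigma_0$ is a section of $m\,p^*\kappa$ over the disc. By the estimate on $\varkappa$, the function
\[
\tfrac1m\log\|\sigma_0(q)\|^2+F(h)
\]
is subharmonic for $0<|q|<1$. It is bounded above near $0$, because $\sigma_0$ vanishes there to order at least $mt$ and the metric on $\kappa$ is continuous. So it obeys the maximum principle on the disc $|q|\le\ee^{-h_*}$, which contains $q_0$. Hence for some $q$ with $|q|=\ee^{-h_*}$,
\[
\tfrac1m\log\|\sigma_0(q_0)\|^2\le\tfrac1m\log\|\sigma_0(q)\|^2-F(h_0)+F(h_*).
\]

The hyperbolic density at $x_i$ in the coordinate $w_i$ equals $2$ on $X$. On $X_q$ it is at most $2\coth\frac r2$, again by the Schwarz lemma. Thus $\|dw_i\|_{q_0}\le\coth\frac r2\cdot\|dw_i\|_q$, and so $\|\sigma(q_0)\|^2\le\ee^{-\eta m}\|\sigma(q)\|^2$.

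Finally, choose $|\arg q|\le\pi$. A real-affine map in the coordinate $\zeta$ shows that $X_q$ is quasiconformal to $X$, with dilatation bounded in terms of $h_0$ and $h_*$. So all these surfaces $X_q$ lie in a compact set $Q_1\supset Q_0$ of $\cM_g$. Take $Q=p^{-1}(Q_1)$.
\end{proof}

\begin{Remark}
For $n=0$, the two lemmas and an exhaustion by compact sets give an inequality valid in every genus $g\ge3$. The ratio $\vol(\kappa-t\delta)/\kappa^{3g-3}$ is at most the Weil--Petersson probability that $X$ contains no noncontractible annulus of modulus greater than $1/(2\sqrt t)$.
\end{Remark}

\begin{Lemma}\label{lm:det}
For every $\beta>0$ there is $r$, depending only on $\beta$, $n$ and $\bc$, with the following property. If the balls of radius $r$ around $x_1,\dots,x_n\in X$ are embedded and pairwise disjoint, then at the point $(X,x_1,\dots,x_n)$ one has
\[
\frac{\theta^N}{N!}\ge(1-\beta)\prod_{i=1}^n\Big(2S(c_i-1)\,\frac{\da(x_i)}{2\pi}\Big)\cdot\frac{\varkappa^{3g-3}}{(3g-3)!}.
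\]
\end{Lemma}

\begin{proof}
Use the horizontal lifts from (W2) at all the points $x_i$. The form $\theta$ becomes block diagonal, and
\begin{gather}\label{eq:block}
\frac{\theta^N}{N!}=\det\Big(1+\sum c_iT_i\Big)\prod_{i=1}^n\Big(c_i\frac{\da(x_i)}{2\pi}\Big)\cdot\frac{\varkappa^{3g-3}}{(3g-3)!}.
\end{gather}
Here $T_i\ge0$ is the operator defined by $\langle T_i\mu,\mu\rangle=\pi\big(2(2-\Delta)^{-1}|\mu|^2\big)(x_i)$. Uniformize $X$ by the unit disc $\mathbb D$ with $0\mapsto x_i$. The Green function of $2-\Delta$ on $\mathbb D$ with pole at $0$ is $\Phi/2\pi$, where
\[
\Phi(z)=\frac{1+|z|^2}{2(1-|z|^2)}\log\frac1{|z|^2}-1>0 .
\]
Hence
\begin{gather}\label{eq:Ti}
\langle T_i\mu,\mu\rangle=\int_{\mathbb D}\Phi\,|\mu|^2\,\da .
\end{gather}
We identify harmonic Beltrami differentials with holomorphic quadratic differentials. This preserves pointwise hyperbolic norms.

First consider the disc itself. For $k\ge2$ let $\varphi_k$ be the positive multiple of $z^{k-2}dz^2$ of unit $L^2$ norm on $\mathbb D$. These differentials are orthogonal with respect to any radial weight. Substituting $y=|z|^2$, we get
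\begin{gather}\label{eq:eigen}
\int_{\mathbb D}\Phi|\varphi_k|^2\da=\frac{\int_0^1\Phi\cdot(1-y)^2y^{k-2}\,dy}{\int_0^1(1-y)^2y^{k-2}\,dy}
=\frac{\frac{2k}{(k^2-1)^2}-\frac2{k(k^2-1)}}{\frac2{k(k^2-1)}}=\frac1{k^2-1}.
\end{gather}

Now fix $k_0$. For $2\le k\le k_0$, let $P_{i,k}$ be the Poincar\'e series of $\varphi_k$ in the uniformization centered at $x_i$. We claim that, as $r\to\infty$, the lift of $P_{i,k}$ to the disc centered at $x_j$ tends to $\varphi_k$ if $i=j$ and to $0$ otherwise. The convergence is uniform on compact subsets of $\mathbb D$ and uniform in $X$.

Indeed, the pointwise norm of $\varphi_k$ at distance $d$ from the origin is $O(\ee^{-2d})$. The terms of the series are indexed by the preimages of $x_i$. For $r\ge1$ these have disjoint unit balls, so $O(\ee^d)$ of them lie within distance $d$ of the origin. Apart from the origin itself, they are all at distance at least $2r$ from it. Their terms therefore sum to $O(\ee^{-2r})$ on compact sets, which proves the claim.

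By unfolding, $\langle P_{i,k},P_{j,l}\rangle$ is the coefficient of $\varphi_l$ in the Taylor series of this lift. So the Gram matrix of the $P_{i,k}$ tends to the identity.

The determinant of $1+\sum c_iT_i$ is at least that of its compression to the span of the $P_{i,k}$, by interlacing of eigenvalues. It decreases further if we restrict the integrals~\eqref{eq:Ti} to a ball of fixed radius $r_0$. As $r\to\infty$, the resulting matrix tends to the diagonal matrix with entries $1+c_ie_k(r_0)$, where $e_k(r_0)$ is the integral~\eqref{eq:eigen} restricted to that ball. As $r_0\to\infty$ we have $e_k(r_0)\to1/(k^2-1)$. Finally,
\[
c\prod_{k\ge2}\Big(1+\frac c{k^2-1}\Big)=c\prod_{k\ge2}\Big(1+\frac{c-1}{k^2}\Big)\prod_{k\ge2}\frac{k^2}{k^2-1}=2S(c-1).
\]
Choosing $k_0$, then $r_0$, then $r$ large, we obtain the lemma from~\eqref{eq:block}.
\end{proof}

\begin{Proposition}\label{pr:upper}
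For fixed $n\ge0$, $b>1$ and $c_i\ge0$,
\[
\limsup_{g\to\infty}\frac{\nu(D_{b,\bc})}{v_{g,n}}\le\Pi(b,\bc).
\]
\end{Proposition}

\begin{proof}
The volume is monotone in $b$ and $c_i$, and $\Pi$ is continuous. So we may assume that $t=b-1$ and the $c_i$ are positive and rational. Fix $0<\ell<2\pi\sqrt t$ and a small $\beta>0$. Then $2\pi^2/\ell>h_*$, so we can choose $h_0$ and $w$ with
\[
h_*<h_0<\frac{4\pi}\ell\arctan(\sinh w).
\]
An embedded collar of half-width $w$ around a simple closed geodesic of length $\ell'$ has modulus $2\arctan(\sinh w)/\ell'$. For $\ell'\le\ell$ it therefore contains an annulus $Z$ as in the definition of admissibility. Choose $r$ so large that Lemma~\ref{lm:det} applies and that $\eta>0$ in Lemma~\ref{lm:schwarz}.

Let $\mathcal G_g\subset\cM_g$ be the set of surfaces $X$ such that
\begin{itemize}
\item some simple closed geodesic of length at most $\ell$ has an embedded collar of half-width $w$;
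\item there are at most $k$ primitive closed geodesics of length at most $2r$;
\item the systole is at least $\ell_0$.
\end{itemize}
A shortest closed geodesic is simple. By facts (a) and (b) of Section~\ref{s:intro}, we can fix $k$ and $\ell_0>0$ so that for all large $g$ the set $\mathcal G_g$ has probability at least
\[
1-\ee^{-\Lambda(\ell^2/4\pi^2)}-\beta .
\]
By Mumford's compactness theorem, $\mathcal G_g$ lies in a compact set $Q_0\subset\cM_g$.

Let $G$ be the set of pointed curves over $\mathcal G_g$ for which the balls of radius $r$ around the $x_i$ are embedded, pairwise disjoint, and disjoint from one such collar. All points of $G$ are $(h_0,r)$-admissible.

For $X\in\mathcal G_g$, these conditions exclude only a bounded area for each successive point $x_i$. The $r$-neighborhood of the collar has area at most $2\ell\sinh(w+r)$. Each earlier point excludes a ball of radius $2r$. Suppose, finally, that the ball of radius $r$ around $x$ is not embedded. Then $x$ lies at distance $d$ from a primitive closed geodesic of some length $\ell'\le2r$, with $\cosh d\cdot\sinh(\ell'/2)\le\sinh r$. Each such geodesic accounts for area at most $4\sinh r$, and there are at most $k$ of them.

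Since $X$ has area $2\pi(2g-2)$, Lemma~\ref{lm:det} gives
\[
\int_G\frac{\theta^N}{N!}\ge(1-\beta)\big(1-\ee^{-\Lambda(\ell^2/4\pi^2)}-\beta\big)(1-o(1))\,(4g)^nv_{g,0}\prod_{i=1}^nS(c_i-1).
\]
Here $(4g)^nv_{g,0}\sim v_{g,n}$ by~\eqref{eq:ratios}. Also $\nu(A)\sim v_{g,n}\prod S(c_i-1)$ by Corollary~\ref{cor:nef}. Lemma~\ref{lm:schwarz} shows that $G$ satisfies the hypothesis of Lemma~\ref{lm:bergman}. Hence
\[
\limsup_{g\to\infty}\frac{\nu(D_{b,\bc})}{v_{g,n}}\le\Big(1-(1-\beta)\big(1-\ee^{-\Lambda(\ell^2/4\pi^2)}-\beta\big)\Big)\prod_{i=1}^nS(c_i-1).
\]
Let $\beta\to0$ and $\ell\to2\pi\sqrt t$.
\end{proof}

\section{Lower bound}\label{s:lower}

The volume lost by imposing vanishing along $\delta_0$ is controlled by volumes on $\Mbar_{g-1,n+2}$. The upper bound for these turns out to be exactly what is needed.

\begin{Proposition}\label{pr:lower}
For fixed $n\ge0$, $b>1$ and $c_i\ge0$,
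\[
\liminf_{g\to\infty}\frac{\nu(D_{b,\bc})}{v_{g,n}}\ge\Pi(b,\bc).
\]
\end{Proposition}

\begin{proof}
For $1\le s\le b$ put $D_s=D_{1,\bc}-(s-1)\delta_0$. These classes lie in $\cP_R(g,n)$ for some $R$ independent of $g$. Let $\xi\colon\Mbar_{g-1,n+2}\to\Mbar_{g,n}$ be the gluing map. Its graph has two automorphisms, so Lemma~\ref{lm:restrict} gives
\begin{gather}\label{eq:step}
\nu(D_b)\ge\nu(D_{1,\bc})-\frac12\int_1^b\nu(\xi^*D_s)\,ds .
\end{gather}

By the pull-back rule, $\xi^*D_s$ lies in $\cP_R(g-1,n+2)$. Its coefficient at $-\delta_0$ is $s$, and its coefficients at the $\psi$-classes are $(c_1,\dots,c_n,s,s)$. Apply Corollary~\ref{cor:reducible} and Proposition~\ref{pr:upper} with $n+2$ marked points, and use $v_{g-1,n+2}\sim2\pi^2v_{g,n}$. For $s>1$ we get
\[
\limsup_{g\to\infty}\frac{\nu(\xi^*D_s)}{2v_{g,n}}\le\pi^2S(s-1)^2\,\ee^{-\Lambda(s-1)}\prod_{i=1}^nS(c_i-1)=-\frac{\partial}{\partial s}\Pi(s,\bc).
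\]
By Corollary~\ref{cor:reducible}, the ratios on the left are bounded uniformly in $g$ and $s$. Fatou's lemma, inequality~\eqref{eq:step} and Corollary~\ref{cor:nef} now give
\[
\liminf_{g\to\infty}\frac{\nu(D_b)}{v_{g,n}}\ge\Pi(1,\bc)+\int_1^b\frac{\partial}{\partial s}\Pi(s,\bc)\,ds=\Pi(b,\bc).
\]
The classes $D_b$ and $D_{b,\bc}$ differ only in the coefficients of the reducible divisors. Corollary~\ref{cor:reducible} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
For fixed $b$ and $\bc$, the ratio $\nu(D_{b,\bc})/v_{g,n}$ tends to $\Pi(b,\bc)$. This is Corollary~\ref{cor:nef} for $b\le1$, and it follows from Propositions~\ref{pr:upper} and~\ref{pr:lower} for $b>1$. The ratio is monotone in each variable and the limit is continuous, so the convergence is uniform on $[0,R]^{n+1}$. Finally, by Corollary~\ref{cor:reducible}, every $D\in\cP_R(g,n)$ satisfies $\nu(D)=\nu(D_{b,\bc})+O(g^{-1/2})v_{g,n}$, with an implied constant depending only on $n$ and $R$.
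\end{proof}

\end{document}
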